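\documentclass[a4paper, reqno]{amsart}
\usepackage[T1]{fontenc}
\usepackage{lmodern}
\usepackage{amssymb}
\usepackage{mathtools}
\usepackage{hyperref}

\newcommand{\proofparagraph}[1]{\medskip\par\noindent{\itshape #1.} }
\DeclarePairedDelimiter{\abs}{\lvert}{\rvert}
\DeclarePairedDelimiter{\norm}{\lVert}{\rVert}
\DeclarePairedDelimiter{\floor}{\lfloor}{\rfloor}
\DeclarePairedDelimiter{\dist}{\langle}{\rangle}
\newcommand{\iverson}[1]{\mathbf{1}[#1]}
\newcommand{\C}{\mathbb{C}}
\newcommand{\Z}{\mathbb{Z}}
\DeclareMathOperator*{\E}{\mathbb{E}}
\newcommand{\calL}{\mathcal{L}}
\newcommand{\calP}{\mathcal{P}}
\newcommand{\calT}{\mathcal{T}}
\newcommand{\dd}{\mathrm{d}}

\newtheorem{theorem}{Theorem}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{remark}
\newtheorem{example}[lemma]{Example}
\newtheorem{remark}[lemma]{Remark}
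\numberwithin{equation}{section}

\begin{document}
\title[Analysis of Regular Sequences along the Primes]{Analysis of Regular
Sequences along the Primes: Transducers and Digit Blocks}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A prime number theorem is proved for all $q$-regular sequences. The sum of
such a sequence over the primes below $N$, weighted by $\log p$, is expressed
by periodic fluctuations up to an error $O(N^{1+\log_q\rho}(\log N)^{-\kappa})$.
Here $\rho$ is the joint spectral radius of a linear representation and
$\kappa$ is arbitrary. This follows from a result which involves no recurrence
at all: if the $q$-ary expansion is cut into $200$ blocks, then the sum over the
primes of a product of \emph{arbitrary} bounded functions of the blocks is the
one predicted by the distribution of the primes modulo small numbers.

Two applications are worked out: the distribution of the output of a transducer
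reading a prime, and primes whose digit blocks lie in given sets.
\end{abstract}

\maketitle

\section{Introduction}
This paper is about sums of $q$-regular sequences over the prime numbers.
For sums over all integers, Dumas~\cite{Dumas} and Heuberger, Krenn and
Prodinger~\cite{HKP} replaced many separate investigations by one
theorem. Sums over primes have so far been treated family by family, starting
with the solution of Gelfond's problem on the sum of digits by Mauduit and
Rivat~\cite{MR10}. Our aim is one theorem that holds for every regular sequence.

Very little of regularity turns out to be needed. What matters is that a
bounded amount of information passes from one part of the digit expansion to the
next. We show that the primes behave as expected against every function with
this property, however complicated it may be within the parts.

Section~\ref{sec:regular} collects what we need about regular sequences, and
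Section~\ref{sec:main} contains the two main theorems. Section~\ref{sec:heuristic}
explains the shape of the answer and the obstacle to proving it. Earlier work
is discussed in Section~\ref{sec:previous}. Sections~\ref{sec:transducer}
and~\ref{sec:sets} are devoted to applications. Two further theorems, and the
proofs of all four, are in the appendix.

\subsection{\texorpdfstring{$q$}{q}-Regular Sequences}\label{sec:regular}
Fix an integer $q\ge2$. A complex sequence $x$ is \emph{$q$-regular} in the sense
of Allouche and Shallit~\cite{AS} if it is the first component of a sequence $v$
of vectors in $\C^d$ such that
\begin{equation}\label{eq:representation}
  v(qn+r)=A_rv(n)\qquad\text{for $0\le r<q$ and $n\ge0$}
\end{equation}
with fixed matrices $A_0$, \dots, $A_{q-1}$. We call this a \emph{linear
representation} of dimension~$d$. For $n=\sum_{i<\nu}r_iq^i$ with digits
$0\le r_i<q$, leading zeros being allowed, we obtain
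\begin{equation}\label{eq:product}
  x(n)=e_1A_{r_0}\dotsm A_{r_{\nu-1}}v(0),\qquad e_1=(1,0,\dots,0).
\end{equation}
The \emph{joint spectral radius} is
$\rho=\lim_{\ell\to\infty}\max\norm{A_{r_1}\dotsm A_{r_\ell}}^{1/\ell}$. We exclude
$v(0)=0$, so that $A_0v(0)=v(0)$ gives $\rho\ge1$.

Let $m(\lambda)$ be the size of the largest Jordan block of
$A_0+\dots+A_{q-1}$ for the eigenvalue $\lambda$. Every eigenvalue has
$\abs\lambda\le q\rho$. By \cite[Theorem~1]{HKP}, for each $\rho'>\rho$,
\begin{equation}\label{eq:HKP}
  \sum_{0\le n<N}x(n)=\sum_{\abs\lambda>\rho'}N^{\log_q\lambda}
  \sum_{0\le k<m(\lambda)}(\log_qN)^k\Phi_{\lambda k}(\log_qN)
  +O\bigl(N^{\log_q\rho'}(\log N)^d\bigr).
\end{equation}
The functions $\Phi_{\lambda k}$ are $1$-periodic and H\"older continuous, and
their Fourier coefficients are given there as residues of the Dirichlet series
of~$x$.

\begin{example}\label{ex:digits}
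The binary sum of digits $s(n)$ has a linear representation with
$v(n)=(s(n),1)^\top$, $A_0=I$ and
$A_1=\bigl(\begin{smallmatrix}1&1\\0&1\end{smallmatrix}\bigr)$. Here $\rho=1$, and
\eqref{eq:HKP} becomes Delange's formula
$\sum_{n<N}s(n)=\frac12N\log_2N+N\Phi(\log_2N)$.
\end{example}

\subsection{Main Result}\label{sec:main}
The letter $p$ always denotes a prime, and $\varphi$, $\mu$ and $\Lambda$ are the
functions of Euler, M\"obius and von Mangoldt, with $\Lambda(0)=0$. We put
\begin{equation}\label{eq:W}
  W\coloneqq q^{d^2}\prod_{1\le k\le d^2}(q^k-1).
\end{equation}

\begin{theorem}\label{thm:simple}
Let $x$ be a $q$-regular sequence with a linear representation of dimension $d$
and joint spectral radius $\rho$. For every $\kappa>0$,
\begin{equation}\label{eq:simple}
  \sum_{p<N}x(p)\log p=\frac{W}{\varphi(W)}
  \sum_{\substack{0\le n<N\\ \gcd(n,W)=1}}x(n)
  +O\Bigl(\frac{N^{1+\log_q\rho}}{(\log N)^{\kappa}}\Bigr).
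\end{equation}
Moreover, there are finitely many pairs $(\lambda,k)$ with $\abs\lambda=q\rho$ and
$k\ge0$, and $1$-periodic H\"older continuous functions $\Psi_{\lambda k}$, all
independent of $\kappa$, such that
\begin{equation}\label{eq:simple-fluctuation}
  \sum_{p<N}x(p)\log p=\sum_{(\lambda,k)}N^{\log_q\lambda}(\log_qN)^k
  \Psi_{\lambda k}(\log_qN)
  +O\Bigl(\frac{N^{1+\log_q\rho}}{(\log N)^{\kappa}}\Bigr).
\end{equation}
\end{theorem}

The proof is in Appendix~\ref{app:simple}. It identifies the $\Psi_{\lambda k}$
as fluctuations of an explicit regular sequence, so the residue formula
of~\cite{HKP} gives their Fourier coefficients.

The error is $O(N(\log N)^{-\kappa})$ whenever $\rho=1$. This covers automatic
sequences, outputs of transducers, numbers of occurrences of scattered subwords
and entries of products of unitary matrices, as well as all sums and products of
these. On the other hand, the theorem gives no information if
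$\sum_{n<N}\abs{x(n)}$ is smaller than $N^{1+\log_q\rho}$ by a power of $N$. This
happens for Pascal's rhombus in~\cite{HKP}. Some limitation of this kind is
unavoidable at present: the indicator function of the numbers $2^k-1$ is
$2$-regular, and its sum over the primes counts Mersenne primes.

We turn to the result behind Theorem~\ref{thm:simple}. Let $X=q^w$ with $w\ge1$,
and let $N=X^{200}$. The $j$th \emph{block} of an integer $n$ is
$[n]_j\coloneqq\floor{n/X^j}\bmod X$. A \emph{block product} is a function
\begin{equation*}
  F(n)=f_0([n]_0)\,f_1([n]_1)\dotsm f_{199}([n]_{199})\qquad(0\le n<N),
\end{equation*}
extended by zero to all other integers, where the
$f_j\colon\{0,\dots,X-1\}\to\C$ are any functions with $\abs{f_j}\le1$.

Write $e(t)=\exp(2\pi it)$, and let $c_r(n)=\sum^*_{a\bmod r}e(an/r)$ be
Ramanujan's sum; the star restricts $a$ to reduced residues. The usual model for
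the primes which takes the moduli up to $R$ into account is
\begin{equation*}
  \Lambda_R(n)\coloneqq\sum_{r\le R}\frac{\mu(r)}{\varphi(r)}c_r(n).
\end{equation*}
Its meaning is seen from the following identity, valid for each positive
integer $V$, in which $\iverson{\,\cdot\,}$ is the indicator of a condition:
\begin{equation}\label{eq:coprime}
  \sum_{r\mid V}\frac{\mu(r)}{\varphi(r)}c_r(n)
  =\frac{V}{\varphi(V)}\iverson{\gcd(n,V)=1}.
\end{equation}

\begin{theorem}\label{thm:blocks}
There are constants $c$, $C>0$ depending only on $q$ with the following property.
For every $B>0$, every $1\le R\le(\log N)^B$ and every block product~$F$,
\begin{equation*}
  \sum_{0\le n<N}\Lambda(n)F(n)=\sum_{0\le n<N}\Lambda_R(n)F(n)
  +O\bigl(N(\log N)^CR^{-c}\bigr).
\end{equation*}
The implicit constant depends only on $q$ and $B$.
\end{theorem}

This is proved in Appendix~\ref{app:blocks}. Taking $R=(\log N)^B$ with large $B$
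saves any given power of $\log N$. We have not optimised the number $200$. The
implicit constants in both theorems are ineffective because Siegel's theorem is
used.

\begin{example}[Continuation of Example~\ref{ex:digits}]
Expand the coprimality condition in \eqref{eq:simple} by \eqref{eq:coprime}.
Suppose that $r$ has an odd prime factor and that $\gcd(a,r)=1$. The matrices
$A_0+e(2^ia/r)A_1$ are triangular, with diagonal entries of modulus at most
$2\cos(\pi/r)$. Hence $\sum_{n<N}s(n)e(an/r)$ is smaller than $N$ by a power
of~$N$, and we may replace $W$ by~$2$. As $s(2n+1)=s(2n)+1$, we find
\begin{equation*}
  \sum_{p<N}s(p)\log p=\frac12N\log_2N+N\Bigl(\Phi(\log_2N)+\frac12\Bigr)
  +O\Bigl(\frac{N}{(\log N)^\kappa}\Bigr)
\end{equation*}
with Delange's function $\Phi$.
\end{example}

\subsection{Heuristic Approach: The Circle Method}\label{sec:heuristic}
Nothing in this section is used in the proofs. The sum in
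Theorem~\ref{thm:blocks} is the integral of the product of
$\sum_{n<N}\Lambda(n)e(-\theta n)$ and $\sum_nF(n)e(\theta n)$ over
$0\le\theta\le1$. The neighbourhoods of the fractions $a/r$ with $r\le R$ suggest
the main term. At most other points, however, both factors may have size
$\sqrt N$. Taking absolute values then gives nothing better than $N$, however
precisely the exponential sum over the primes is known.

We therefore proceed differently. In a bilinear sum of the values $F(mn)$, adding
a small multiple of a power of $X$ to $n$ alters only a certain window of blocks
of $mn$. This will show that the sum over the primes is small as soon as a single
inner function $f_j$ has no large Fourier coefficient. By duality, all inner
functions can then be replaced, one at a time, by exponentials $e(\theta_jy)$.
For the resulting block products, classical results on $L$-functions suffice.

\subsection{Relation to Previous Work}\label{sec:previous}
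The expansion \eqref{eq:HKP} is due to Dumas~\cite{Dumas}. The Fourier
coefficients were determined in~\cite{HKP}; see also~\cite{HK}.

Mauduit and Rivat proved prime number theorems for the sum of digits~\cite{MR10}
and for the Rudin--Shapiro sequence~\cite{MR15}. The latter paper gives a general
criterion, which requires control of carries and decay of the Fourier transform
across the scales. With Drmota~\cite{DMR}, they obtained a local limit theorem
for the sum of digits of primes. M\"ullner~\cite{Muellner} proved a prime number
theorem for a large class of automatic sequences, and Adamczewski, Drmota and
M\"ullner~\cite{ADM} showed that logarithmic densities along the primes exist
for all of them. For the M\"obius function, Bourgain~\cite{BourgainWalsh} treated
all Walsh functions and Konieczny~\cite{Konieczny} all $q$-semimultiplicative
sequences. Theorem~\ref{thm:simple} needs neither a finite set of values nor a
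multiplicative structure nor a Fourier condition. We know of no earlier result
which, like Theorem~\ref{thm:blocks}, admits arbitrary functions of blocks
covering the whole expansion.

Bourgain~\cite{BourgainDigits} prescribed a positive proportion of the digits of
a prime, and Maynard~\cite{Maynard} found primes with a missing digit. Their sets
are highly structured, but thinner than our error term allows, so their results
are not contained in ours.

Several of our tools have a history. The removal of digits by shifting a variable
is due to Mauduit and Rivat. Shifts by multiples of a power of the base are used
to move the window in~\cite{BourgainWalsh}, and Spiegelhofer~\cite{Spiegelhofer}
removed digits repeatedly in linear sums. The replacement of a function by its
dual function is borrowed from additive combinatorics; see Peluse and
Prendiville~\cite{PP}. Zero-free regions for powerful moduli were applied to
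digits of primes by Harman and K\'atai~\cite{HarmanKatai}.

\section{Transducers Reading Primes}\label{sec:transducer}
Consider a complete deterministic subsequential transducer with $d$ states which
reads the $q$-ary expansion of $n$, least significant digit first. In state $j$,
the digit $r$ leads to a state $t(j,r)$ and produces an output $o(j,r)$. A final
output $o(j)$ is added if the run ends in state~$j$. The initial state is~$1$,
and $\calT(n)$ is the sum of all outputs.

The sequence $\calT$ is $q$-regular with $\rho=1$; see~\cite[Section~2]{HKP} and
the corresponding appendix there. Theorem~\ref{thm:simple} thus gives its mean
and all its moments over the primes, including the fluctuations. For integer
outputs we can determine the whole distribution.

\begin{corollary}\label{cor:transducer}
Suppose that all outputs are integers, and define $W$ by \eqref{eq:W}. For every
$\kappa>0$,
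\begin{equation*}
  \sum_{m\in\Z}\,\abs[\Bigg]{\sum_{\substack{p<N\\ \calT(p)=m}}\log p
  -\frac{W}{\varphi(W)}
  \sum_{\substack{n<N,\ \calT(n)=m\\ \gcd(n,W)=1}}1}
  =O\Bigl(\frac{N}{(\log N)^\kappa}\Bigr).
\end{equation*}
\end{corollary}

Consequently, central and local limit theorems for $\calT$ on the integers coprime
to $W$ carry over to the primes. No connectivity or aperiodicity of the transducer
is assumed.

\begin{proof}
For real $\alpha$, let $A_r$ have the entry $e(\alpha o(j,r))$ at position
$(j,t(j,r))$ for each~$j$, and zeros elsewhere. Let $v=(e(\alpha o(j)))_j$. These
matrices and $v$ have norm~$1$ with respect to the maximum norm. If $n$ has
exactly $\nu$ digits $r_0$, \dots, $r_{\nu-1}$, then
$e(\alpha\calT(n))=e_1A_{r_0}\dotsm A_{r_{\nu-1}}v$. Apply the second part of
Theorem~\ref{thm:matrices} below for each $\nu$ and discard the proper prime
powers. We get
\begin{equation*}
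  \sum_{p<N}e(\alpha\calT(p))\log p-\frac{W}{\varphi(W)}
  \sum_{\substack{n<N\\ \gcd(n,W)=1}}e(\alpha\calT(n))
  =O\Bigl(\frac{N}{(\log N)^{\kappa+1}}\Bigr)
\end{equation*}
uniformly in $\alpha$. Multiply by $e(-\alpha m)$ and integrate over
$0\le\alpha\le1$. Only $O(\log N)$ values of $m$ occur, so the result follows.
\end{proof}

\section{Primes with Restricted Digit Blocks}\label{sec:sets}
Let $N=X^{200}$ as in Theorem~\ref{thm:blocks}. Choose any sets
$S_0,\dots,S_{199}\subseteq\{0,\dots,X-1\}$, and let $S$ consist of the integers
$0\le n<N$ with $[n]_j\in S_j$ for all~$j$. The set $S$ may lie in a single residue
class, so a local condition is needed. It is enough to impose it on one block.

\begin{corollary}\label{cor:sets}
For every $\kappa>0$ there is a $B>0$ with the following property. Suppose that
for some $j\ge1$ we have
\begin{equation*}
  \abs[\bigg]{\sum_{y\in S_j}e(ay/r)}\le\frac{X}{(\log N)^{2B}}
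\end{equation*}
whenever $1<r\le(\log N)^B$ and $\gcd(r,aq)=1$. Then
\begin{equation*}
  \sum_{p\in S}\log p=\frac{q}{\varphi(q)}\,\#\{n\in S:\gcd(n,q)=1\}
  +O\Bigl(\frac{N}{(\log N)^\kappa}\Bigr),
\end{equation*}
with an implicit constant depending only on $q$ and $\kappa$.
\end{corollary}
\begin{proof}
Apply Theorem~\ref{thm:blocks} to the indicator function of $S$, with
$R=(\log N)^B$ and $B\ge\kappa$ sufficiently large. By \eqref{eq:coprime}, the
terms of $\Lambda_R$ with $r\mid q$ give the main term. For any other squarefree
$r$ and $\gcd(a,r)=1$, the reduced denominator of $X^ja/r$ exceeds $1$ and is
coprime to~$q$. The sum $\sum_{n\in S}e(an/r)$ is a product over the blocks, so it
is at most $N/R^2$ in modulus. These $r$ contribute at most $N/R$ in total.
\end{proof}

\begin{remark}
A read-once branching program of width $d$ reads the digits in order, has $d$
states, and may use a different transition rule at each position. Its output is
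a matrix product as in Theorem~\ref{thm:matrices} below. Thus no such program
whose width is a fixed power of $\log N$ can distinguish $\Lambda$ from
$\Lambda_R$, once $R$ is a sufficiently large power of $\log N$.
\end{remark}

\begin{thebibliography}{99}
\bibitem{ADM} B.~Adamczewski, M.~Drmota and C.~M\"ullner, \emph{(Logarithmic)
densities for automatic sequences along primes and squares}, Trans. Amer. Math.
Soc. \textbf{375} (2022), 455--499.
\bibitem{AS} J.-P.~Allouche and J.~Shallit, \emph{The ring of $k$-regular
sequences}, Theoret. Comput. Sci. \textbf{98} (1992), 163--197.
\bibitem{BourgainWalsh} J.~Bourgain, \emph{M\"obius--Walsh correlation bounds and
an estimate of Mauduit and Rivat}, J. Anal. Math. \textbf{119} (2013), 147--163.
\bibitem{BourgainDigits} J.~Bourgain, \emph{Prescribing the binary digits of
primes, II}, Israel J. Math. \textbf{206} (2015), 165--182.
\bibitem{DMR} M.~Drmota, C.~Mauduit and J.~Rivat, \emph{Primes with an average sum
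of digits}, Compos. Math. \textbf{145} (2009), 271--292.
\bibitem{Dumas} P.~Dumas, \emph{Joint spectral radius, dilation equations, and
asymptotic behavior of radix-rational sequences}, Linear Algebra Appl.
\textbf{438} (2013), 2107--2126.
\bibitem{HarmanKatai} G.~Harman and I.~K\'atai, \emph{Primes with preassigned
digits II}, Acta Arith. \textbf{133} (2008), 171--184.
\bibitem{HK} C.~Heuberger and D.~Krenn, \emph{Asymptotic analysis of regular
sequences}, Algorithmica \textbf{82} (2020), 429--508.
\bibitem{HKP} C.~Heuberger, D.~Krenn and H.~Prodinger, \emph{Analysis of summatory
functions of regular sequences: transducer and Pascal's rhombus},
arXiv:1802.03266, 2018.
\bibitem{Iwaniec} H.~Iwaniec, \emph{On zeros of Dirichlet's $L$ series}, Invent.
Math. \textbf{23} (1974), 97--104.
\bibitem{IK} H.~Iwaniec and E.~Kowalski, \emph{Analytic number theory}, American
Mathematical Society, 2004.
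\bibitem{Jungers} R.~Jungers, \emph{The joint spectral radius: theory and
applications}, Springer, 2009.
\bibitem{Konieczny} J.~Konieczny, \emph{M\"obius orthogonality for
$q$-semimultiplicative sequences}, Monatsh. Math. \textbf{192} (2020), 853--882.
\bibitem{MR10} C.~Mauduit and J.~Rivat, \emph{Sur un probl\`eme de Gelfond: la
somme des chiffres des nombres premiers}, Ann. of Math. (2) \textbf{171} (2010),
1591--1646.
\bibitem{MR15} C.~Mauduit and J.~Rivat, \emph{Prime numbers along Rudin--Shapiro
sequences}, J. Eur. Math. Soc. \textbf{17} (2015), 2595--2642.
\bibitem{Maynard} J.~Maynard, \emph{Primes with restricted digits}, Invent. Math.
\textbf{217} (2019), 127--218.
\bibitem{Montgomery} H.~L.~Montgomery, \emph{Topics in multiplicative number
theory}, Lecture Notes in Math. 227, Springer, 1971.
\bibitem{Muellner} C.~M\"ullner, \emph{Automatic sequences fulfill the Sarnak
conjecture}, Duke Math. J. \textbf{166} (2017), 3219--3290.
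\bibitem{PP} S.~Peluse and S.~Prendiville, \emph{Quantitative bounds in the
nonlinear Roth theorem}, Invent. Math. \textbf{238} (2024), 865--903.
\bibitem{Spiegelhofer} L.~Spiegelhofer, \emph{The level of distribution of the
Thue--Morse sequence}, Compos. Math. \textbf{156} (2020), 2560--2587.
\end{thebibliography}

\appendix

\section{Results}\label{app:results}

\subsection{Definitions and Notations}
The following conventions apply to the whole appendix.
\begin{itemize}
\item Until the last section, $X=q^w$, $N=X^{200}$ and $\calL=\log N$. We may
assume that $w$ is large, as all estimates are trivial for bounded~$w$.
\item The letters $c$ and $C$ denote positive constants which depend only on $q$
and may change from line to line. Constants implied by $\ll$ and $O$ may depend
on $q$ and $\varepsilon$. Any other dependence is stated.
\item $\E$ denotes an average over integers, $\dist t$ the distance from $t$ to
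$\Z$, and $\tau$ the divisor function. Integrals without limits are over $[0,1]$.
\item For a finitely supported $f$, we write $\widehat f(\theta)=\sum_yf(y)e(\theta y)$.
For the factors of a block product we put
\begin{equation*}
  \delta_j\coloneqq\frac1X\Bigl(1+\max_\theta\abs{\widehat f_j(\theta)}\Bigr).
\end{equation*}
\item We call $f_j$ \emph{linear} if $f_j(y)=e(\theta y)$ for some real $\theta$.
\item The indices $96$, $97$, $98$ are \emph{central}. An index $j$ with
$2\le j\le196$ is \emph{admissible} for $F$ if it is central, or if $f_{96}$,
$f_{97}$ and $f_{98}$ are all linear.
\item A \emph{window} $[a,b)$ with $0\le a<b\le200$ gives a factorisation
$F=F^-GF^+$ on $\Z$, where
\begin{equation*}
  F^-(n)=\prod_{j<a}f_j([n]_j),\qquad G(n)=\prod_{a\le j<b}f_j([n]_j).
\end{equation*}
The function $F^+$ consists of the other factors and the condition $0\le n<N$.
Thus $F^-$ has period $X^a$, $G$ has period $X^b$, and $F^+(n)$ depends only on
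$\floor{n/X^b}$.
\item We set $Z\coloneqq\floor{2^{w/4}}$. Then $X^c\ll Z\le X^{1/4}$, and
$Z^{-1}\ll\delta_j^c$ for every~$j$.
\end{itemize}

\subsection{Oscillating Blocks}
One oscillating factor already forces cancellation over the primes.

\begin{theorem}\label{thm:oscillating}
For every block product $F$ and every $2\le j\le196$,
\begin{equation*}
  \sum_n\Lambda(n)F(n)\ll N\calL^C\delta_j^c.
\end{equation*}
\end{theorem}

For the Thue--Morse sequence we have $\delta_j\ll X^{-c}$, which gives a power
saving as in~\cite{MR10}. The point of the theorem is that nothing is required of
the other $199$ factors. It is proved in Appendix~\ref{app:oscillating}.

\subsection{Matrix Products}
Fix any norm on $\C^d$. Let $\nu\ge2$, and let $A^{(i)}_r$ for $0\le i<\nu$ and
$0\le r<q$ be matrices of induced norm at most~$1$. Let $v$ be a column vector of
norm at most $1$, and $u$ a row vector of dual norm at most~$1$. For
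$n=\sum_{i<\nu}r_iq^i$ with $0\le r_i<q$, set
\begin{equation*}
  x(n)=uA^{(0)}_{r_0}\dotsm A^{(\nu-1)}_{r_{\nu-1}}v.
\end{equation*}

\begin{theorem}\label{thm:matrices}
Let $J$ be an interval contained in $[0,q^\nu)$.
\begin{enumerate}
\item For $1\le R\le\nu^B$, we have
\begin{equation*}
  \sum_{n\in J}\bigl(\Lambda(n)-\Lambda_R(n)\bigr)x(n)\ll d^{199}q^\nu\nu^CR^{-c},
\end{equation*}
with an implicit constant depending only on $q$ and $B$.
\item If the matrices do not depend on $i$, then, with $W$ as in \eqref{eq:W},
\begin{equation*}
  \sum_{n\in J}\Bigl(\Lambda(n)-\frac{W}{\varphi(W)}\iverson{\gcd(n,W)=1}\Bigr)x(n)
  \ll q^\nu\nu^{-\kappa}
\end{equation*}
for every $\kappa>0$, with an implicit constant depending only on $q$, $d$
and~$\kappa$.
\end{enumerate}
\end{theorem}
The proof is in Appendix~\ref{app:matrices}.

\section{Auxiliary Estimates}\label{app:auxiliary}
Let $U$ be a trigonometric polynomial whose frequencies lie in an interval of
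length $D$. If the points $\theta_i$ are $\eta$-separated modulo~$1$, then
\begin{equation}\label{eq:sieve}
  \sum_i\abs{U(\theta_i)}^k\ll(D+\eta^{-1})\int\abs{U(\theta)}^k\,\dd\theta
  \qquad\text{for $k\in\{1,2\}$}.
\end{equation}
For $k=2$ this is the large sieve. For $k=1$ it is Gallagher's lemma
\cite[Chapter~1]{Montgomery} combined with Bernstein's inequality.

The first lemma bounds the autocorrelation of a window by that of one block.

\begin{lemma}\label{lem:autocorrelation}
Let $G$ belong to the window $[a,b)$, and let $a\le j<b$. There is a function
$\gamma\ge0$ on $\{0,\dots,X-1\}$ with the following properties.
\begin{enumerate}
\item Let $t\in\Z$. The mean of $G(y+t)\overline{G(y)}$, taken over the
$y\bmod X^b$ in any given residue class modulo $X^j$, has modulus at most
$\gamma([t]_j)$.
\item If $0\le i<j$, $s\in\Z$, $0<\abs s\le X$ and $M\ge X^{j-i+1}$, then
\begin{equation*}
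  \E_{1\le m\le M}\gamma([msX^i]_j)^2\ll\delta_j^2.
\end{equation*}
\end{enumerate}
\end{lemma}
\begin{proof}
Extend $f_j$ by zero, and set $K(h)=X^{-1}\sum_yf_j(y+h)\overline{f_j(y)}$ and
\begin{equation*}
  \gamma(h)=\sum_{\sigma\in\{0,1\}}\bigl(\abs{K(h+\sigma)}+\abs{K(h+\sigma-X)}\bigr).
\end{equation*}
Fixing $y$ modulo $X^j$ fixes the factors below block $j$, as well as the carry
$\sigma$ into block $j$ in the addition $y+t$. Split the mean according to whether
a carry leaves block~$j$. In either case the factors above block $j$ do not depend
on $[y]_j$. Averaging over $[y]_j$ gives $K([t]_j+\sigma)$ in one case and
$K([t]_j+\sigma-X)$ in the other. This proves~(1).

By Parseval's identity,
$\sum_h\abs{K(h)}^2=X^{-2}\int\abs{\widehat f_j}^4\le X\delta_j^2$. Hence
$\E_h\gamma(h)^2\ll\delta_j^2$. As $m$ runs through a full period modulo
$X^{j-i+1}$, the product $ms$ is uniformly distributed on the multiples of
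$\gcd(s,X^{j-i+1})\le X^{j-i}$. Therefore $[msX^i]_j=[ms]_{j-i}$ takes each value
with frequency at most $2/X$. Covering $[1,M]$ by full periods proves~(2).
\end{proof}

A \emph{jump} of a function $H$ on $\Z/P\Z$ is a residue $y$ with
$H(y+1)\ne H(y)$. The next lemma replaces the values at the products $mn$ by a
mean. It is essential that the function may depend on~$m$.

\begin{lemma}\label{lem:equidistribution}
Let $1\le M\le N$ and $2\le P\le N$. For $1\le m\le M$, let
$H_m\colon\Z/P\Z\to\C$ satisfy $\abs{H_m}\le1$ and have at most $J$ jumps. For
every non-empty interval $I$ of integers and every $\varepsilon>0$,
\begin{equation*}
  \E_{n\in I}\,\abs[\Big]{\E_{m\le M}\Bigl(H_m(mn)-\E_{y\bmod P}H_m(y)\Bigr)}^2
  \ll N^\varepsilon\Bigl(J+\frac PM\Bigr)\Bigl(\frac1P+\frac1{\abs I}\Bigr).
\end{equation*}
\end{lemma}
\begin{proof}
Write $H_m(y)=\sum_{-P/2<h\le P/2}b_m(h)e(hy/P)$. The term $h=0$ is the mean. By
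the triangle inequality, it suffices to treat each of the $O(\calL)$ ranges
$D/2<\abs h\le D$ with $D=P/2^i\ge1$ and $i\ge1$. In such a range,
\begin{equation}\label{eq:tail}
  \sum_h\abs{b_m(h)}^2\ll\min\{1,J/D\}.
\end{equation}
Indeed, for $s=\floor{P/(2D)}$ we have $1/8\le\abs{hs}/P\le1/2$. So Parseval's
identity bounds the sum by a constant times
$\E_y\abs{H_m(y+s)-H_m(y)}^2\le4Js/P$.

The range contributes $\sum_kz_ke(kn/P)$ to the inner average, where
\begin{equation*}
  z_k=\frac1{\floor M}\sum_{hm=k}b_m(h)\qquad\text{for $0<\abs k\le DM$}.
\end{equation*}
Each $k$ has $O(N^\varepsilon)$ representations. By Cauchy--Schwarz and
\eqref{eq:tail}, we get $\sum_k\abs{z_k}^2\ll N^\varepsilon M^{-1}\min\{1,J/D\}$. Cut $I$
into at most $\abs I/P+1$ intervals of length at most $P$ and apply
\eqref{eq:sieve} to each. The mean square over $I$ is
\begin{equation*}
  \ll\Bigl(\frac1P+\frac1{\abs I}\Bigr)(DM+P)\sum_k\abs{z_k}^2,
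\end{equation*}
which gives the assertion.
\end{proof}

\begin{lemma}\label{lem:L1}
Let $k\le200$, and suppose that $\ell$ of the functions $f_0$, \dots, $f_{k-1}$
are linear. Then
\begin{equation*}
  \int\prod_{j<k}\abs{\widehat f_j(X^j\theta)}\,\dd\theta\ll X^{(k-\ell)/2}\calL^\ell.
\end{equation*}
\end{lemma}
\begin{proof}
For $1$-periodic functions $g$ and $h$ we have
\begin{equation*}
  \int g(\theta)h(X\theta)\,\dd\theta
  =\int h(\theta)\E_{0\le i<X}g\Bigl(\frac{\theta+i}X\Bigr)\,\dd\theta.
\end{equation*}
Use this to remove the factors in turn. For $g=\abs{\widehat f_j}$, the average
is at most $X^{1/2}$ by Cauchy--Schwarz and Parseval. If $f_j$ is linear, then
$\widehat f_j$ is a geometric sum and the average is $O(\log X)$.
\end{proof}

\section{Bilinear and Linear Sums}\label{app:bilinear}

\subsection{Bilinear Sums}
We first treat sums in which one variable is somewhat shorter than $\sqrt N$.

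\begin{lemma}\label{lem:bilinear}
Let $X^2<M\le X^{99}$ and $L=64N/M$. Suppose that $\alpha_m\ll\calL\tau(m)^5$ and
$\beta_n\ll\calL\tau(n)^5$. For every $2\le j\le196$,
\begin{equation*}
  \Sigma\coloneqq\sum_{1\le m\le M}\sum_{1\le n\le L}\alpha_m\beta_nF(mn)
  \ll N\calL^C\delta_j^c.
\end{equation*}
\end{lemma}
\begin{proof}
\proofparagraph{Choice of the Window}
Define the integer $k$ by $X^{k-1}<M\le X^k$, so that $3\le k\le99$. We can
choose an integer $a$ with
\begin{equation*}
  \max\{1,j-k+2\}\le a\le\min\{j-1,198-k\}.
\end{equation*}
Let $b=a+k+1\le199$ and $Q=X^a$, and use the window $[a,b)$. Note that
$MQ\le X^{b-1}$ and $Q\le L/X^2$.

\proofparagraph{Removing the Other Blocks}
Put $\beta_n=0$ outside $[1,L]$, and let $I=[-L,L]\cap\Z$. Then
\begin{equation*}
  \Sigma=\sum_{m\le M}\alpha_m\sum_{n\in I}\E_{0\le l<Z}\beta_{n+lQ}F(m(n+lQ)).
\end{equation*}
The factor $F^-(m(n+lQ))$ is independent of $l$. The same holds for $F^+$, unless
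$mn$ lies within $mZQ$ of a multiple of $X^b$. For fixed $m$, the number of such
$n\in I$ is
\begin{equation*}
  \ll(mL/X^b+1)ZQ\ll LX^{-3/4}.
\end{equation*}
The coefficients are $O(N^\varepsilon)$, so we obtain
\begin{equation*}
  \abs\Sigma\le\sum_{m\le M}\sum_{n\in I}\abs{\alpha_m}\,
  \abs[\Big]{\E_l\beta_{n+lQ}G(m(n+lQ))}+O(NX^{-1/2}).
\end{equation*}
Apply Cauchy--Schwarz in $(m,n)$, expand the square, and apply Cauchy--Schwarz
in $(l,l',n)$. The second moment of $\alpha$ and the fourth moment of $\beta$ are
$O(\calL^C)$. Hence
\begin{equation}\label{eq:bilinear-CS}
  \abs{\Sigma/N}^4\ll X^{-2}+\calL^C\E_{0\le l,l'<Z}\,\E_{n\in I}\,
  \abs[\Big]{\E_{m\le M}H_m(mn)}^2,
\end{equation}
where $H_m(y)=G(y+mlQ)\overline{G(y+ml'Q)}$.

\proofparagraph{Passing to the Mean}
The function $H_m$ has period $X^b$ and $O(X^{k+1})$ jumps. By
Lemma~\ref{lem:equidistribution}, replacing $H_m(mn)$ by the mean of $H_m$ causes
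a mean square error
\begin{equation*}
  \ll N^\varepsilon\Bigl(X^{-a}+\frac1M+\frac{X^{k+1}}L+\frac{X^b}{ML}\Bigr)
  \ll\frac{N^\varepsilon}X.
\end{equation*}
By Lemma~\ref{lem:autocorrelation}(1), the mean of $H_m$ has modulus at most
$\gamma([m(l-l')Q]_j)$. We have $a<j$ and $M>X^{k-1}\ge X^{j-a+1}$. For $l\ne l'$,
Lemma~\ref{lem:autocorrelation}(2) therefore bounds its mean square over $m$ by
$O(\delta_j^2)$. The pairs with $l=l'$ have proportion $1/Z$. So the right side
of \eqref{eq:bilinear-CS} is $O(\calL^C(\delta_j^2+Z^{-1}))$.
\end{proof}

\subsection{Linear Sums}
Let $t_m=t_m(F)\coloneqq\abs{\sum_{n\ge0}F(mn)}$. We have to go slightly beyond
$m=\sqrt N$, and this is where admissibility enters.

\begin{lemma}\label{lem:linear}
Let $2\le j\le196$. Then
\begin{equation}\label{eq:linear-small}
  \sum_{m\le X^{99}}t_m\ll N\calL^C\delta_j^c.
\end{equation}
If $j$ is admissible for $F$, then the same bound holds for the sum over
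$m\le2X^{101}$.
\end{lemma}
\begin{proof}
We have $\widehat F(\theta)=\prod_i\widehat f_i(X^i\theta)$ and
\begin{equation}\label{eq:tm}
  t_m=\frac1m\,\abs[\bigg]{\sum_{h\bmod m}\widehat F(h/m)}.
\end{equation}

\proofparagraph{Small Moduli}
Let $m\le X^2$. Put $U(\theta)=\widehat f_0(\theta)\widehat f_1(X\theta)$ and
$V(\theta)=\widehat f_{198}(\theta)\widehat f_{199}(X\theta)$. Then
\begin{equation*}
  \abs{\widehat F(\theta)}\le\delta_jX^{196}\abs{U(\theta)V(X^{198}\theta)}.
\end{equation*}
By \eqref{eq:sieve},
\begin{equation*}
  \sum_{h\bmod m}\abs{U(h/m)}^2\ll X^4,\qquad
  \sum_{h\bmod m}\abs{V(X^{198}h/m)}^2\ll X^4\gcd(m,X^{198}).
\end{equation*}
So $t_m\ll N\delta_j\gcd(m,X^{198})^{1/2}/m$. Summing over $m\le X^2$ gives
\begin{equation*}
  \ll N\delta_j\calL\sum_{g\mid X^{198}}g^{-1/2}\ll N\delta_j\calL,
\end{equation*}
because all prime factors of $X$ divide~$q$.

\proofparagraph{Medium Moduli}
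Cut $(X^2,X^{99}]$ into dyadic ranges. In each, apply Lemma~\ref{lem:bilinear}
with $\beta_n=1$ and with $\alpha_m$ of modulus $1$ chosen to remove the absolute
value. The terms with $n=0$ are negligible. This completes the proof of
\eqref{eq:linear-small}.

\proofparagraph{Large Moduli, Linear Central Blocks}
Suppose that $f_{96}$, $f_{97}$ and $f_{98}$ are linear. Reducing the fractions
in \eqref{eq:tm} gives
\begin{equation*}
  \sum_{m\le2X^{101}}t_m\ll\calL\sum_{r\le2X^{101}}\frac1r\,
  \abs[\bigg]{\sideset{}{^*}\sum_{a\bmod r}\widehat F(a/r)}.
\end{equation*}
Since $c_r(n)=\sum_{m\mid\gcd(r,n)}m\mu(r/m)$, the inner sum has modulus at most
$\sum_{m\mid r}mt_m$. So the terms with $r\le X^{99}$ contribute
$O(\calL^2\sum_{m\le X^{99}}t_m)$, which is covered by \eqref{eq:linear-small}.

Now let $M/2<r\le M$ with $X^{99}<M\le2X^{101}$. The fractions $a/r$ are
$M^{-2}$-separated. By \eqref{eq:sieve} with $k=1$ and Lemma~\ref{lem:L1}, they
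contribute
\begin{equation*}
  \ll\frac{\calL}M(N+M^2)X^{197/2}\calL^3\ll NX^{-1/2}\calL^4.
\end{equation*}
This settles the lemma in the present case.

\proofparagraph{Large Moduli, Central Index: Two Shifts}
It remains to bound $\Sigma=\sum_{M/2<m\le M}t_m$ for $X^{99}<M\le2X^{101}$ and
central~$j$. We use the window $[95,102)$ and put $Q=X^{95}$, $L=2N/M$ and
$I=[-L,L]\cap\Z$. Note that $L\ge X^{99}$. We have
\begin{equation*}
  t_m\le\sum_{n\in I}\,\abs[\Big]{\E_{0\le l_1,l_2<Z}F(m(n+l_1+l_2Q))}.
\end{equation*}
In this average, $F^-$ does not depend on $l_2$. The factor $F^+$ does not depend
on $l_1$, unless $m(n+l_2Q)$ lies within $mZ$ of a multiple of $X^{102}$. For
fixed $m$ and $l_2$, the proportion of such $n$ is
$O(MZ/X^{102}+Z/L)=O(X^{-3/4})$.

For functions $a_1$ and $a_2$ bounded by $1$, two applications of Cauchy--Schwarz
give
\begin{equation*}
  \abs[\Big]{\E_{l_1,l_2}a_1(l_1)a_2(l_2)g(l_1,l_2)}^4\le\E_{l_1,l_1',l_2,l_2'}
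  g(l_1,l_2)\overline{g(l_1',l_2)}\,\overline{g(l_1,l_2')}g(l_1',l_2').
\end{equation*}
Apply this with $g(l_1,l_2)=G(m(n+l_1+l_2Q))$, and then use H\"older's
inequality. The right side is non-negative, so we may extend the range of $m$ to
$1\le m\le M'$, where $M'\in[M,2M]$ is a multiple of~$X^7$. We obtain
\begin{equation}\label{eq:linear-CS}
  (\Sigma/N)^4\ll X^{-3}+\E_{l_1,l_1',l_2,l_2'}\,\E_{n\in I}\,\E_{m\le M'}H_m(mn).
\end{equation}
Here $H_m$ is the corresponding product of four translates of $G$ or
$\overline G$. It has period $X^{102}$ and $O(X^7)$ jumps.
Lemma~\ref{lem:equidistribution} lets us replace $H_m(mn)$ by the mean of $H_m$
with an error $O(1/X)$. Write $t=l_1-l_1'$, $s=l_2-l_2'$ and
$G_h(y)=G(y+h)\overline{G(y)}$. The mean of $H_m$ is then
\begin{equation}\label{eq:mean}
  \E_{y\bmod X^{102}}G_{mt}(y+msQ)\overline{G_{mt}(y)}.
\end{equation}

\proofparagraph{Large Moduli, Central Index: The Mean}
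The cases with $st=0$ have proportion $O(1/Z)$, so assume $st\ne0$. Divide
$[1,M']$ into runs of $X^7$ consecutive integers. If $m$ and $m'$ lie in the same
run, then $G_{mt}(y)=G_{m't}(y)$ for all but a proportion $O(X^7Z/Q)=O(1/X)$ of
the~$y$. We may therefore replace $G_{mt}$ by $G_{m't}$ in \eqref{eq:mean} and
average over $m$ and $m'$ in the run independently.

As $m$ traverses the run, $msQ$ is uniformly distributed on the multiples of $gQ$
modulo $X^{102}$, where $g=\gcd(s,X^7)$. Since $g\le Z\le2^w$, each prime divides
$g$ at most $w$ times, and so $g\mid X$. The average over $m$ thus equals the
average, over the residue classes modulo $gQ$, of the squared modulus of the mean
of $G_{m't}$ on that class. As $gQ$ divides $X^{96}$ and $j\ge96$,
Lemma~\ref{lem:autocorrelation}(1) bounds it by $\gamma([m't]_j)^2$.

Finally, $M'\ge X^{99}\ge X^{j+1}$, so Lemma~\ref{lem:autocorrelation}(2) with
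$i=0$ applies to the average over~$m'$. The right side of \eqref{eq:linear-CS} is
therefore $O(\delta_j^2+Z^{-1})$.
\end{proof}

\section{Linearising the Blocks: Proof of Theorem~\ref{thm:oscillating}}
\label{app:oscillating}
Throughout this section, $1\le R\le X$. No constant depends on~$R$. The formula for
$c_r(n)$ used above, together with $r/\varphi(r)\ll\calL$, gives
\begin{equation}\label{eq:model}
  \Lambda_R(n)=\sum_{\substack{m\mid n\\ m\le R}}\lambda_m,\qquad
  \lambda_m=m\sum_{\substack{r\le R\\ m\mid r}}\frac{\mu(r)\mu(r/m)}{\varphi(r)}
  \ll\calL^2.
\end{equation}

\begin{proposition}\label{prop:control}
Let $\Theta$ be $\Lambda$ or $\Lambda-\Lambda_R$. If $j$ is admissible for $F$, then
\begin{equation*}
  \sum_n\Theta(n)F(n)\ll N\calL^C\delta_j^c.
\end{equation*}
\end{proposition}
\begin{proof}
For $\Lambda_R$, the bound follows from \eqref{eq:model} and
\eqref{eq:linear-small}. For $\Lambda$ we use Heath-Brown's identity
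\cite[Chapter~13]{IK}: for $1\le n<N$,
\begin{equation*}
  \Lambda(n)=\sum_{k=1}^3(-1)^{k-1}\binom3k
  \sum_{\substack{m_1\dotsm m_kn_1\dotsm n_k=n\\ m_1,\dots,m_k\le N^{1/3}}}
  \mu(m_1)\dotsm\mu(m_k)\log n_1.
\end{equation*}
Restrict each variable to a range $(V/2,V]$ with $V$ a power of two. This produces
$O(\calL^6)$ non-empty sums, and in each the product of the $V$ is at most $64N$.

\proofparagraph{No Long Variable}
Suppose that every $V$ is at most $X^{99}$. If their product is at most $X^2$, the
sum is trivially small. Otherwise, some of them have a product
$M\in(X^2,X^{99}]$: take a single $V>X^2$ if there is one, and else multiply them
up until $X^2$ is first exceeded. Group these variables into $m$ and the others
into $n$, and apply Lemma~\ref{lem:bilinear}.

\proofparagraph{A Long Variable}
If some $V$ exceeds $X^{99}$, then it belongs to one of the $n_i$. The product $m$
of the other variables is at most $2X^{101}$ and has a coefficient
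$\alpha_m\ll\calL\tau(m)^5$. A logarithmic weight on the long variable is removed
by partial summation at the cost of a factor $O(\calL)$. It remains to estimate
\begin{equation*}
  \sum_{m\le2X^{101}}\abs{\alpha_m}\max_J\,\abs[\bigg]{\sum_{n:\,mn\in J}F(mn)},
\end{equation*}
where $J$ runs over the subintervals of $[0,N)$. By Fourier inversion for the
indicator of $J$, the maximum is at most
\begin{equation*}
  \int\min\{N,\dist\theta^{-1}\}\,t_m(F_\theta)\,\dd\theta,\qquad
  F_\theta(n)=F(n)e(\theta n).
\end{equation*}
The weight has integral $O(\calL)$. The function $F_\theta$ is a block product
with the same $\delta_j$, and $j$ is admissible for it. As $t_m\ll N/m$,
Cauchy--Schwarz gives
\begin{equation*}
  \sum_m\abs{\alpha_m}t_m(F_\theta)\ll
  \Bigl(N\sum_m\frac{\abs{\alpha_m}^2}m\Bigr)^{1/2}
  \Bigl(\sum_mt_m(F_\theta)\Bigr)^{1/2}.
\end{equation*}
Lemma~\ref{lem:linear} concludes the proof.
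\end{proof}

\begin{lemma}\label{lem:replacement}
Let $\Theta$ be $\Lambda$ or $\Lambda-\Lambda_R$, and write
$S(F)=N^{-1}\sum_n\Theta(n)F(n)$. If $j$ is admissible for $F$, then $f_j$ can be
replaced by a linear function such that the resulting block product $F'$ satisfies
\begin{equation*}
  S(F)\ll\calL^C\bigl(\abs{S(F')}+X^{-1}\bigr)^c.
\end{equation*}
\end{lemma}
\begin{proof}
Define the dual function
\begin{equation*}
  D(y)=\frac XN\sum_{\substack{0\le n<N\\ [n]_j=y}}\Theta(n)\prod_{i\ne j}f_i([n]_i).
\end{equation*}
If $f_j$ is replaced by any function $g$, then $S(F)$ becomes $\E_yg(y)D(y)$. The
range of summation is a union of intervals of length $X^j\ge R$. By
\eqref{eq:model} and $\Lambda(n)\le\calL$, we therefore have $\abs D\le K$ for some
$1\le K\ll\calL^3$.

Choose $g=\overline D/K$, and let $F'$ be a linear replacement with the largest
value of $\abs{S(F')}$. Then
\begin{equation*}
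  \frac1X\max_\theta\abs{\widehat g(\theta)}
  \le\max_\theta\,\abs[\Big]{\E_yD(y)e(\theta y)}=\abs{S(F')}.
\end{equation*}
The index $j$ is admissible for the block product containing~$g$. By
Cauchy--Schwarz and Proposition~\ref{prop:control},
\begin{equation*}
  \abs{S(F)}^2\le\E_y\abs{D(y)}^2=K\E_yg(y)D(y)
  \ll\calL^C\bigl(\abs{S(F')}+X^{-1}\bigr)^c.\qedhere
\end{equation*}
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:oscillating}]
For central $j$, this is Proposition~\ref{prop:control}. Otherwise, apply
Lemma~\ref{lem:replacement} to the three central indices in turn. This leaves
$f_j$ unchanged and makes $j$ admissible, so the proposition can be applied to the
resulting block product.
\end{proof}

\section{Linear Blocks: Proof of Theorem~\ref{thm:blocks}}\label{app:blocks}
In this section $1\le R\le\calL^B$, and implicit constants may also depend on~$B$.
We write $\Theta=\Lambda-\Lambda_R$ and note that $\abs{\Theta(n)}\le\calL+R$ for
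$0\le n\le N$.

\subsection{Classical Results}
We use the following facts. Below, $\chi$ is a Dirichlet character modulo $k$, and
$\beta+i\gamma$ runs over the non-trivial zeros of $L(s,\chi)$.
\begin{itemize}
\item Vinogradov's estimate \cite[Chapter~13]{IK}: if $\gcd(a,r)=1$ and
$\abs{\theta-a/r}\le r^{-2}$, then for $x\ge2$,
\begin{equation}\label{eq:Vinogradov}
  \sum_{n\le x}\Lambda(n)e(\theta n)\ll
  \bigl(xr^{-1/2}+x^{4/5}+(xr)^{1/2}\bigr)(\log x)^4.
\end{equation}
\item The explicit formula \cite[Chapter~5]{IK}: for $k\le N$, $T\ge2$ and an
interval $I\subseteq[T,N]$ of length $\abs I$,
\begin{equation}\label{eq:explicit}
  \sum_{n\in I}\Lambda(n)\chi(n)=\iverson{\chi\text{ principal}}\abs I
  -\sum_{\abs\gamma\le T}\int_Ix^{\beta-1+i\gamma}\,\dd x+O(N\calL^2/T).
\end{equation}
\item Montgomery's density estimate \cite[Theorem~12.1]{Montgomery}: for
$1/2\le\sigma\le1$ and $T\ge2$,
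\begin{equation}\label{eq:density}
  \sum_{\chi\bmod k}\#\{\beta\ge\sigma,\ \abs\gamma\le T\}
  \ll(kT)^{3(1-\sigma)}(\log kT)^{14}.
\end{equation}
There are $O(kT\log kT)$ zeros with $\abs\gamma\le T$ altogether.
\item Iwaniec's zero-free region \cite[Theorem~2]{Iwaniec}: let $k\ge3$, let $k^*$
be the product of the primes dividing $k$, and let $\ell=\log(k(\abs\gamma+3))$.
For an absolute constant $c_0>0$, all zeros for all characters modulo $k$ satisfy
\begin{equation}\label{eq:zero-free}
  \beta\le1-\frac{c_0}{\log k^*+(\ell\log2\ell)^{3/4}},
\end{equation}
apart from at most one real zero belonging to a real character. The conductor of a
real character is at most $4k^*$, so Siegel's theorem gives
$1-\beta\gg_\varepsilon(k^*)^{-\varepsilon}$ for this zero.
\end{itemize}

\subsection{Primes in Progressions}
\begin{lemma}\label{lem:major}
Let $Q$ have the same prime factors as $q$. Let $\gcd(r,aq)=1$, $r\le X^{12}$ and
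$Qr\le X^{14}$. For every interval $I\subseteq[X^{197},N]$ of length $X^{187}$ and
every $b$,
\begin{equation*}
  \sum_{\substack{n\in I\\ n\equiv b\bmod Q}}\Theta(n)e(an/r)
  \ll\frac{\abs I}Q\calL^{15}R^{-1/3}.
\end{equation*}
\end{lemma}
\begin{proof}
Put
\begin{equation*}
  \mathcal M=\frac{\abs I}{\varphi(Q)}\frac{\mu(r)}{\varphi(r)}\iverson{\gcd(b,q)=1}.
\end{equation*}
Note that $Q/\varphi(Q)=q/\varphi(q)$ and $\abs I/Q\ge X^{173}$.

\proofparagraph{The Model}
Expand $\Lambda_R$ into the exponentials $e(hn/s)$ with squarefree $s\le R$ and
$\gcd(h,s)=1$. Those with $Q(h/s+a/r)\notin\Z$ give geometric sums of size
$O(sr)$. In all others, $s=s_1r$ with $s_1\mid q$, and $h/s+a/r$ runs through
the reduced fractions with denominator $s_1$ modulo~$1$. So $\Lambda_R$ contributes
\begin{equation*}
  \frac{\abs I}Q\frac{\mu(r)}{\varphi(r)}
  \sum_{\substack{s_1\mid q\\ s_1r\le R}}\frac{\mu(s_1)}{\varphi(s_1)}c_{s_1}(b)
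  +O(R^2r).
\end{equation*}
By \eqref{eq:coprime}, the first term equals $\mathcal M$ if $qr\le R$. It is
$O(\abs I/(Q\varphi(r)))$ in any case.

\proofparagraph{The Primes}
If $\gcd(b,q)>1$, then $\Lambda$ contributes $O(\calL^2)$. Otherwise it
contributes, up to $O(\calL^2)$,
\begin{equation*}
  \frac1{\varphi(Q)\varphi(r)}\sum_{\chi_1\bmod Q}\,\sum_{\chi_2\bmod r}
  \overline{\chi_1}(b)\chi_2(a)\mathfrak g(\overline{\chi_2})
  \sum_{n\in I}\Lambda(n)\chi_1\chi_2(n).
\end{equation*}
The Gauss sum $\mathfrak g$ has modulus at most $\sqrt r$, and equals $\mu(r)$ for
the principal character. Apply \eqref{eq:explicit} with $k=Qr$ and $T=X^{35}$.
The principal character gives $\mathcal M$, and the error terms add up to
$O(X^{171}\calL^2)$.

Suppose that all zeros with $\abs\gamma\le T$ satisfy $\beta\le1-\eta$, where
$0\le\eta\le1/2$. We have $(kT)^3\le X^{147}$. Partial summation and
\eqref{eq:density} give
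\begin{equation*}
  \sum_{\chi\bmod k}\sum_{\abs\gamma\le T}X^{197(\beta-1)}
  \ll kT\calL X^{-197/2}+\calL^{15}\int_{1/2}^{1-\eta}X^{-50(1-\sigma)}\,\dd\sigma
  \ll\calL^{15}X^{-50\eta}.
\end{equation*}
Hence $\Lambda$ contributes
\begin{equation*}
  \mathcal M+O\biggl(\frac{\abs I}Q
  \Bigl(\frac{\sqrt r}{\varphi(r)}\calL^{15}X^{-50\eta}+\frac1X\Bigr)\biggr).
\end{equation*}

\proofparagraph{Comparison}
If $qr>R$, take $\eta=0$ and use $\sqrt r/\varphi(r)\ll r^{-1/3}\ll R^{-1/3}$. Then
each of the two contributions is within the asserted bound. If $qr\le R$, the main
terms cancel. In that case $k^*\le\calL^B$, so \eqref{eq:zero-free} and Siegel's
theorem allow $\eta\gg\calL^{-4/5}$. Then $X^{-50\eta}$ is smaller than every fixed
negative power of~$\calL$.
\end{proof}

\begin{lemma}\label{lem:progression}
Let $1\le z<X^3$, and let $\calP$ be the intersection of
$[zX^{197},(z+1)X^{197})$ with a residue class modulo $X^2$. Uniformly for
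real~$\alpha$,
\begin{equation*}
  \sum_{n\in\calP}\Theta(n)e(\alpha n)\ll X^{195}\calL^{15}R^{-1/3}.
\end{equation*}
\end{lemma}
\begin{proof}
Adding a multiple of $X^{-2}$ to $\alpha$ does not change the modulus of the sum.

\proofparagraph{Major Arcs}
Suppose that after such a change, $\abs{\alpha-a/r}\le X^{12}/N$ for some
reduced fraction with $r\le X^{12}$. Write $r=r_1r_2$, where $r_2$ is coprime to $q$
and all prime factors of $r_1$ divide $q$. Then $e(an/r)=e(a_1n/r_1)e(a_2n/r_2)$ with
$\gcd(a_2,r_2)=1$. Cut $\calP$ into residue classes modulo $Q=X^2r_1$ in intervals
of length $X^{187}$. On each piece, $e(\alpha n)$ is a constant of modulus one
times $e(a_2n/r_2)$, up to $O(1/X)$. Summing Lemma~\ref{lem:major} over the
pieces proves the bound.

\proofparagraph{Minor Arcs}
Otherwise, apply Dirichlet's approximation theorem to each $\alpha+i/X^2$. It gives
a reduced fraction $a/r$ with $r\le N/X^{12}$ and
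$\abs{\alpha+i/X^2-a/r}\le X^{12}/(rN)$, and necessarily $r>X^{12}$. Detect the
residue class by averaging over $i\bmod X^2$. By \eqref{eq:Vinogradov}, the
contribution of $\Lambda$ is $O(X^{194}\calL^4)$.

For $s\le R$ and any $h$, our assumption gives
$\dist{X^2(\alpha+h/s)}\ge X^{14}/N$. Summing geometric series shows that
$\Lambda_R$ contributes $O(RX^{186})$. Both bounds are sufficient.
\end{proof}

\subsection{Proof of Theorem~\ref{thm:blocks}}
\begin{proof}[Proof of Theorem~\ref{thm:blocks}]
Apply Lemma~\ref{lem:replacement} first to the three central indices. After that,
every index $2\le j\le196$ is admissible, and we apply the lemma to each of the
remaining ones. We obtain a block product $F'$ in which $f_2$, \dots, $f_{196}$
are linear and for which
\begin{equation}\label{eq:linearised}
  S(F)\ll\calL^C\bigl(\abs{S(F')}+X^{-1}\bigr)^c.
\end{equation}
The exponents $c$ and $C$ do not depend on $B$.

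Write $n=n'+X^2y+X^{197}z$ with $0\le n'<X^2$, $0\le y<X^{195}$ and $0\le z<X^3$.
Then $F'(n)$ is the product of a function of $(n',z)$ bounded by $1$ and of a
function $E(y)$ made up of $195$ linear blocks. We have
$E(y)=\int\widehat E(\theta)e(-\theta y)\,\dd\theta$, and
$\int\abs{\widehat E}\ll\calL^{195}$ by Lemma~\ref{lem:L1}. For fixed $n'$ and $z$,
the function $e(-\theta y)$ is a constant multiple of $e(-\theta n/X^2)$. We use
Lemma~\ref{lem:progression} for $z\ge1$ and the trivial bound for $z=0$. This gives
$S(F')\ll\calL^{210}R^{-1/3}$. Inserting this into \eqref{eq:linearised} proves the
theorem.
\end{proof}

\section{Matrix Products: Proof of Theorem~\ref{thm:matrices}}\label{app:matrices}
For the second part we must show that matrices which do not depend on the position
can only detect the primes dividing~$W$. Set
\begin{equation*}
  M(\theta)=\frac1q\sum_{0\le r<q}e(r\theta)A_r,\qquad
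  M_\ell(\theta)=M(\theta)M(q\theta)\dotsm M(q^{\ell-1}\theta).
\end{equation*}

\begin{lemma}\label{lem:twisted}
Let $A_0$, \dots, $A_{q-1}$ have norm at most $1$ with respect to some norm on
$\C^d$. If $r$ is squarefree, $r\nmid W$ and $\gcd(a,r)=1$, then
\begin{equation*}
  \norm{M_\ell(a/r)}\le2\exp(-c_1\ell/\log r),
\end{equation*}
where $c_1>0$ depends only on $q$ and $d$.
\end{lemma}
\begin{proof}
Put $D=d^2$ and $\eta=1/(4D+4)$, and fix $L$ with $q^L\ge2DqW$.

\proofparagraph{One Contraction}
We claim that $\dist{W\theta}\ge1/(2q)$ implies $\norm{M_{L+D}(\theta)}\le1-\eta$.
Let $\theta_i=q^i\theta$ for $0\le i\le D$. All $M(\,\cdot\,)$ have norm at most
$1$, so it is enough to find an $i$ with $\norm{M_L(\theta_i)}\le1-\eta$.

For $i<i'$, the number $q^{i'}-q^i$ divides $W$, so
$\dist{\theta_{i'}-\theta_i}\ge1/(2qW)$. Consider the functions
$E_i(n)=e(-\theta_in)$ on $0\le n<q^L$ with the normalised $\ell^2$ norm. Their
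pairwise inner products have modulus at most $qW/q^L\le1/(2D)$. Hence
\begin{equation}\label{eq:Gram}
  \norm[\Big]{\sum_ia_iE_i}_2^2\ge\frac12\sum_i\abs{a_i}^2
\end{equation}
for all coefficients $a_i$.

Assume that $\norm{M_L(\theta_i)}>1-\eta$ for all $i$. Choose unit vectors $u_i$
and $v_i$ such that $u_iM_L(\theta_i)v_i$ is real and exceeds $1-\eta$. Let
$g_i(n)=u_iA_{r_0}\dotsm A_{r_{L-1}}v_i$, where $r_0$, \dots, $r_{L-1}$ are the
digits of~$n$. Then $\abs{g_i}\le1$ and $\E_ng_i(n)\overline{E_i(n)}>1-\eta$, so
$\norm{g_i-E_i}_2^2<2\eta$. The $D+1$ functions $g_i$ lie in the span of the $D$
entries of the matrix product. So $\sum_ia_ig_i=0$ for some $a_i$ with
$\sum_i\abs{a_i}^2=1$. It follows that
\begin{equation*}
  \norm[\Big]{\sum_ia_iE_i}_2^2=\norm[\Big]{\sum_ia_i(E_i-g_i)}_2^2<2\eta(D+1)=\frac12.
\end{equation*}
This contradicts \eqref{eq:Gram} and proves the claim.

\proofparagraph{Many Contractions}
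Some prime factor of $r$ does not divide $W$, and hence does not divide $q$. So
$\dist{Wq^ia/r}\ge1/r$ for all~$i$. Multiplication by $q$ multiplies $\dist t$ by
$q$ whenever $\dist t<1/(2q)$. Therefore, any $\floor{\log_2r}+1$ consecutive
indices include an $i$ with $\dist{Wq^ia/r}\ge1/(2q)$. By the claim, any
$L+D+\floor{\log_2r}$ consecutive factors of $M_\ell(a/r)$ have a product of norm at
most $1-\eta$. The lemma follows.
\end{proof}

\begin{proof}[Proof of Theorem~\ref{thm:matrices}]
\proofparagraph{First Part}
Let $w=\lceil\nu/200\rceil$, so that $q^\nu\le N\ll q^\nu$. Append identity matrices
for the positions $\nu\le i<200w$. By Auerbach's lemma, $\C^d$ has a basis of unit
vectors whose dual basis consists of unit functionals. Expand the matrix product in
this basis at each of the $199$ boundaries between blocks. This writes $x$ on
$[0,N)$ as a sum of $d^{199}$ block products.

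A condition $n<M$ with $M<N$ splits into $200$ cases according to the highest
block in which $n$ and $M$ differ, and the indicator of each case is a block
product. So the indicator of $J$ is a signed sum of at most $400$ block products.
Now apply Theorem~\ref{thm:blocks}.

\proofparagraph{Second Part}
Use the first part with $R=\nu^B$, where $B$ is so large that its bound is
$O(q^\nu\nu^{-\kappa})$. We may assume $R\ge W$. By \eqref{eq:coprime}, it remains
to estimate
\begin{equation}\label{eq:remaining}
  \sum_{\substack{r\le R\\ r\nmid W}}\frac{\mu(r)}{\varphi(r)}
  \sideset{}{^*}\sum_{a\bmod r}\,\sum_{n\in J}x(n)e(an/r).
\end{equation}
Partition $J$ into intervals $[zq^\ell,(z+1)q^\ell)$, using each $\ell$ at most $2q$
times. The sum over such an interval has modulus at most
$q^\ell\norm{M_\ell(a/r)}$. We use the trivial bound for $\ell<\nu/2$ and
Lemma~\ref{lem:twisted} otherwise. Then \eqref{eq:remaining} is
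\begin{equation*}
  \ll R\Bigl(q^{\nu/2}+q^\nu\exp\Bigl(-\frac{c_1\nu}{2\log R}\Bigr)\Bigr)
  \ll q^\nu\nu^{-\kappa}.\qedhere
\end{equation*}
\end{proof}

\section{Proof of Theorem~\ref{thm:simple}}\label{app:simple}
\begin{proof}[Proof of Theorem~\ref{thm:simple}]
Here $N$ is an arbitrary large integer, and implicit constants may depend on the
linear representation and on~$\kappa$.

\proofparagraph{The Sum over the Primes}
The matrices $A_r$ can be brought simultaneously into block triangular form with
irreducible diagonal blocks. Products of $\ell$ matrices from an irreducible family
with joint spectral radius at most $\rho$ are $O(\rho^\ell)$; see
\cite[Chapters~1 and~2]{Jungers}. As there are at most $d$ diagonal blocks, we get
\begin{equation*}
  \norm{A_{r_1}\dotsm A_{r_\ell}}\ll(\ell+1)^{d-1}\rho^\ell.
\end{equation*}
Let $\nu=\lceil\log_qN\rceil$ and $\rho_\nu=\rho\exp(1/\nu)$. Define a norm by
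\begin{equation*}
  \norm y_*=\sup_{\ell\ge0}\,\max_{r_1,\dots,r_\ell}
  \rho_\nu^{-\ell}\norm{A_{r_1}\dotsm A_{r_\ell}y}.
\end{equation*}
Then $\norm y\le\norm y_*\ll\nu^{d-1}\norm y$, and the matrices $A_r/\rho_\nu$ have
induced norm at most~$1$. By \eqref{eq:product}, the restriction of $x$ to
$[0,q^\nu)$ is $O(\rho^\nu\nu^{d-1})$ times a sequence as in the second part of
Theorem~\ref{thm:matrices}. The estimate there is uniform in the norm. We apply it
with $\kappa+d$ in place of $\kappa$ and note that $\rho^\nu\ll N^{\log_q\rho}$. The
proper prime powers contribute $O(N^{1/2+\log_q\rho}(\log N)^{d})$. This proves
\eqref{eq:simple}.

\proofparagraph{The Fluctuations}
Let $P_r$ be the $W\times W$ matrix with entries
$\iverson{b\equiv qb'+r\bmod W}$, indexed by the residues $b$ and~$b'$. The vector
\begin{equation*}
  \widetilde v(n)=\bigl(\iverson{n\equiv b\bmod W}\,v(n)\bigr)_{b\bmod W}
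\end{equation*}
satisfies \eqref{eq:representation} with the matrices $P_r\otimes A_r$. Every
product of the $P_r$ has exactly one entry $1$ in each column and zeros elsewhere.
Hence the new representation also has joint spectral radius~$\rho$.

The sequence
\begin{equation*}
  \frac W{\varphi(W)}\iverson{\gcd(n,W)=1}\,x(n)
\end{equation*}
is a linear combination of the components of $\widetilde v(n)$. Apply
\eqref{eq:HKP} to it with any $\rho<\rho'<q\rho$. The error term and the
eigenvalues of modulus less than $q\rho$ contribute less than $N^{1+\log_q\rho}$ by
a power of~$N$. The eigenvalues of $\sum_rP_r\otimes A_r$ of modulus $q\rho$ give
the main terms of \eqref{eq:simple-fluctuation}.
\end{proof}

\end{document}
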